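# Donaldson invariants of surfaces with $p_g=q=0$ in every chamber

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ellingsrud and Göttsche computed the leading terms of the *change* of the Donaldson invariants of a surface with $p_g=q=0$ across a good wall. Later work found this change in closed form. We determine the invariants *themselves*, for every such surface, in every chamber and every degree. The answer is a finite sum of coefficients of explicit modular expressions, weighted by Seiberg–Witten invariants.

## 1. Results

### 1.1 Previous work

Let $S$ be a smooth complex projective surface with $p_g=q=0$.

- Ellingsrud–Göttsche [EG], and independently Friedman–Qin [FQ], expressed the wall-crossing terms for good walls through Hilbert schemes and computed their leading terms.
- Göttsche [G] found a modular formula for these terms, assuming the Kotschick–Morgan conjecture. Göttsche–Nakajima–Yoshioka [GNY1] proved it for projective surfaces, and Mochizuki [M] removed the restriction to good walls.
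- Wall-crossing determines the invariants of *rational* surfaces, which after a blow-up have a chamber where the invariants vanish [G, GZ]. For other surfaces it determines only differences. Special cases were computed, for instance in [K, MS].
- Mochizuki's formula [M], strengthened recently in [X], reduces the invariants to Hilbert scheme integrals. In [GNY2] these were evaluated for $p_g>0$, proving Witten's conjecture for regular surfaces with $p_g>0$.

For $p_g=0$, a formula in terms of Seiberg–Witten invariants was conjectured by Göttsche–Zagier [GZ] at the boundary of the positive cone, and derived physically in all chambers by Moore–Witten [MW]. To my knowledge it has remained unproved for non-rational surfaces in general. We prove such a formula for all surfaces with $p_g=q=0$.

### 1.2 Notation

Let $T$ be the torsion subgroup of $\operatorname{Pic}S=H^2(S,\mathbb Z)$. Put $\Gamma=\operatorname{Pic}S/T$, $K=K_S$ and $k=K^2$. The lattice $\Gamma$ is unimodular of signature $(1,9-k)$. Let $\mathcal P\subset\Gamma_{\mathbb R}$ be the open positive cone containing the ample classes. Intersection products are written by juxtaposition.

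Fix $c\in\operatorname{Pic}S$ with image $w\in\Gamma$, and fix $d=4c_2-w^2-3\ge0$. A *wall* is a hyperplane $\xi^\perp$ with $\xi\in w+2\Gamma$ and $-d-3\le\xi^2<0$. Let $H$ be an ample class on no wall.

If $w\notin2\Gamma$, the moduli space $M_H$ of semistable rank two sheaves with Chern classes $c,c_2$ consists of slope-stable sheaves. Put
$$D_H=(-1)^{(w^2+wK)/2}\int_{[M_H]^{\rm vir}}\exp\mu(\alpha+xp),\qquad \mu(\beta)=\big(c_2(\mathbb E)-\tfrac14c_1(\mathbb E)^2\big)/\beta .$$
Here $\mathbb E$ is a universal sheaf, $p$ is the point class, and $\alpha\in H_2(S,\mathbb Q)=\Gamma_{\mathbb Q}$. Giving $\alpha$ weight 1 and $x$ weight 2, $D_H$ is a polynomial of weight $d$. For simply connected $S$ it is the classical Donaldson invariant [KT].

Call an integral class $H$ *odd* if $wH$ is odd. When $w\notin 2\Gamma$, rays of odd classes are dense, so we may take $H$ odd without changing its chamber.

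If $w\in2\Gamma$, we use the usual definition by blowing up (cf. [GZ, (2.5.2)]). Then $D_H$ is the coefficient of $t$ in the weight $d+1$ invariant of the one-point blow-up, with class $w+e$ and polarization $H-\delta e$ ($\delta>0$ small), evaluated at $\alpha+te$.

Let $\mathcal C$ be the set of characteristic vectors $s\in\Gamma$ with $s^2\ge k$. Recall that $s^2\equiv k \pmod 8$. Let $\eta(t)=1,\frac12,0$ for $t>0$, $t=0$, $t<0$ respectively. For $s\in\mathcal C$ and $0\ne L\in\overline{\mathcal P}$ put
$$\nu(s)=\#\{a\in\operatorname{Pic}S:\ h^0(a)>0,\ 2a-K=s\text{ in }\Gamma\},\qquad SW_L(s)=\nu(s)-|T|\,\eta(sL).$$
For generic $L$ this is the Seiberg–Witten invariant in the chamber of $L$, summed over torsion. We use only the displayed definition.

Let $q=e^{2\pi i\tau}$ and $E_2=1-24\sum\sigma_1(n)q^n$, and put
$$\theta_2=\sum q^{(n+1/2)^2/2},\quad \theta_3=\sum q^{n^2/2},\quad \theta_4=\sum(-1)^nq^{n^2/2},\quad f=\theta_2\theta_3,\quad g=\theta_3\theta_4,$$
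$$Q=\frac{6(\theta_2^4+\theta_3^4)x+(\theta_2^4+\theta_3^4-E_2)\alpha^2}{6f^2},\qquad 
\tilde Q=\frac{6(\theta_3^4+\theta_4^4)x+(\theta_3^4+\theta_4^4+E_2)\alpha^2}{6g^2}.$$
Write $\{\cdot\}_d$ for the part of weight $d$, and $[\cdot]_0$ for the coefficient of $q^0$ in that part. For $\xi\in w+2\Gamma$ and characteristic $s$ define
$$\Delta_\xi=8\,i^{1-w^2}(-1)^{(\xi-w)^2/4}\Big[q^{-\xi^2/8}\,\theta_4^k\,f^{-3}\,e^{i\xi\alpha/f+Q}\Big]_0,$$
$$W_s=-2\,(-1)^{(w^2+ws)/2}\Big[q^{-s^2/8}\,\theta_2^k\,g^{-3}\,e^{s\alpha/g+\tilde Q}\Big]_0 .$$
Counting powers of $q$ shows that $\Delta_\xi=0$ if $\xi^2<-d-3$, that $W_s=0$ if $s^2<k$, and that
$$W_s=-2^{k+1}(-1)^{(w^2+ws)/2}\{e^{s\alpha+\alpha^2/2+2x}\}_d\qquad\text{if }s^2=k. \tag{1}$$

Call a primitive class $F\in\Gamma\cap\overline{\mathcal P}$ *admissible* if $F^2=0$, $wF$ is odd, and $sF\ne0$ for all $s\in\mathcal C$. This is a condition on the lattice only. The class $F$ need not be nef.

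### 1.3 Statements

**Theorem.** *Let $S$ be any smooth projective surface with $p_g=q=0$. Let $H$ be ample and on no wall, and let $F$ be admissible. Then*
$$\boxed{\,D_H=|T|\sum_{\substack{\xi\in w+2\Gamma\\ \xi H>0>\xi F}}\Delta_\xi\;+\;\sum_{s\in\mathcal C}SW_F(s)\,W_s\,}\tag{2}$$
*and both sums are finite.*

**This determines all the invariants of $S$.** A *marking* of an odd lattice $\Gamma$ is an orthogonal basis $h,e_1,\dots,e_n$ with $h\in\mathcal P$, $h^2=1$ and $e_i^2=-1$. If $w$ is neither characteristic nor in $2\Gamma$, then $w(h-e_i)$ is odd for some $i$. This $h-e_i$ is admissible, because a characteristic vector orthogonal to it has square at most $1-n=k-8$. Every other case reduces to this one after at most two blow-ups, by the definition for $w\in2\Gamma$ and by (B) below.

Subtracting (2) for two polarizations gives back the wall-crossing formula of [EG, GNY1, M], which is an input to the proof. What is new is the value of the invariant itself, which wall-crossing leaves undetermined.

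**Corollary 1.** *For every $w$, the expression $|T|^{-1}\big(D_H-\sum_{s\in\mathcal C}SW_H(s)W_s\big)$ depends only on $(\Gamma,w,H,d)$.*

This is the decomposition predicted in [MW], where the lattice-theoretic term is the $u$-plane integral. Its explicit value is $V(H)$ in (11). We do not use the analytic definition of that integral.

**Corollary 2.** *Let $S$ be minimal of general type with $p_g=q=0$. Let $Y$ be a del Pezzo surface with an isometry $\Gamma\cong\operatorname{Pic}Y$ taking $H$ to an ample class. Then, for all $w$ and $d$,*
$$D_H^S=|T|\,D_H^Y+(-1)^{(w^2+wK)/2}\,2^{k+1}\Big\{e^{\alpha^2/2+2x}\big(e^{K\alpha}-(-1)^{w^2}e^{-K\alpha}\big)\Big\}_d .$$

For example, this gives the invariants of every fake projective plane in terms of those of $\mathbb P^2$.

**Method.** Mochizuki's theory shows that $D_H$ is linear in $\nu$, with coefficients depending only on the lattice. The idea of finding such coefficients from examples is used by Feehan–Leness [FL] for $b^+>1$. Here we never compute them. We show instead that, for $k\le-1$ and suitable $H$, the Seiberg–Witten function of $S$ is a linear combination of those of rational surfaces, under various identifications of their lattices with $\Gamma$.

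The main quoted results are labelled (A)–(G).

## 2. Preliminaries

**(A) Wall-crossing** [M, §1.4 and Ch. 7], [GNY1, §§4–5]. *For odd ample classes $H_\pm$,*
$$D_{H_+}-D_{H_-}=|T|\sum_{\xi H_+>0>\xi H_-}\Delta_\xi .$$
Mochizuki writes the left side as a sum of Hilbert scheme integrals over decompositions $c=a_1+a_2$. These integrals are universal in the intersection numbers, and [GNY1] evaluates them as $\Delta_{a_1-a_2}$. That paper states the result for simply connected $S$. In general each $\xi\in w+2\Gamma$ arises from $|T|$ decompositions, as in [EG].

**(B) Blow-up** [KT]. *Let $H$ be odd and let $\hat S$ be the blow-up of $S$ at a point. For $\alpha\in\Gamma_{\mathbb Q}$ and small $\delta>0$, the invariant of $\hat S$ with class $c$ and polarization $H-\delta e$ equals $D_H$.*

Replacing $\xi$ by $-\xi$ multiplies the sign in $\Delta_\xi$ by $(-1)^{w^2}$ and the bracket by $(-1)^d$. Hence
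$$\Delta_{-\xi}=-\Delta_\xi. \tag{3}$$

We often use the following finiteness fact. If $L,L'\in\Gamma\cap\overline{\mathcal P}$, only finitely many $\xi\in\Gamma$ with $\xi^2\ge -C$ satisfy $\xi L>0>\xi L'$. Indeed, the projection of $\xi$ to the plane $\langle L,L'\rangle$ has square at most a negative constant times $|\xi L|\,|\xi L'|$, and the orthogonal complement of this plane is negative definite. Also, the hyperplanes $\xi^\perp$ with $\xi\neq0$ and $\xi^2\ge-C$ are locally finite in $\mathcal P$.

**Lemma 1.**

(a) *For $s\in\mathcal C$ we have $\nu(s)+\nu(-s)=|T|$. Hence $SW_L(-s)=-SW_L(s)$.*

(b) *For $H$ ample, $SW_H$ has finite support. It vanishes if $KH<0$.*

(c) *Let $\hat S\to S$ be a blow-up at a point and $\hat s=s+re\in\hat{\mathcal C}$. Then $s^2-k\ge\hat s^2-\hat k\ge0$ and $\hat\nu(\hat s)=\nu(s)$.*

(d) *Suppose $K$ is nef, $a$ is effective, $s=2a-K\in\mathcal C$ and $-s\in\mathcal P$. Then $a=0$.*

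*Proof.* (a) There are $|T|$ classes $a$ with $2a-K=s$ in $\Gamma$, and each has $\chi(a)=1+(s^2-k)/8\ge1$. So $a$ or $K-a$ is effective. They are not both effective, since $p_g=0$.

(b) If $\nu(s)>0$, then $sH\ge-KH$. With (a), this bounds $|sH|$ on the support of $SW_H$. Since $s^2\ge k$, the support is finite. If $KH<0$, then $\nu(s)>0$ forces $sH>0$, and (a) gives $\nu(s)=|T|\eta(sH)$.

(c) The inequality holds because $r$ is odd. If $\hat a$ is effective, so is its push-forward $a$. If $\hat K-\hat a$ is effective, so is $K-a$. Now use the dichotomy in the proof of (a) on both surfaces.

(d) Since $K-2a\in\mathcal P$, the class $K$ is numerically nonzero. So $0<-sK=k-2aK\le k$. The Hodge index theorem gives $k^2\le s^2k\le(sK)^2\le k^2$. Equality forces $s=-K$. Thus $a$ is effective and numerically trivial, so $a=0$. ∎

Part (b) and the finiteness fact show that the sums in (2) are finite.

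On a one-point blow-up, with the same $w$ and with $\alpha\in\Gamma_{\mathbb Q}$, the series defining $\theta_4$ and $\theta_2$ give
$$\sum_{j\in\mathbb Z}\hat\Delta_{\xi+2je}=\Delta_\xi,\qquad \sum_{r\text{ odd}}\hat W_{s+re}=W_s. \tag{4}$$

## 3. Independence of $F$

The next lemma is a form of the structure theorem of [GZ]. We include the proof to fix the constants.

**Lemma 2.** *For admissible $F$ and $G$,*
$$\sum_{\xi G>0>\xi F}\Delta_\xi=\sum_{s\in\mathcal C}\big(\eta(sF)-\eta(sG)\big)W_s .$$
*Consequently the right side of (2) does not depend on $F$.*

*Proof.* Assume $F\ne G$ and put $\rho(\lambda)=\eta(\lambda G)-\eta(\lambda F)$. For $a,b\in\Gamma_{\mathbb R}$ let
$$\vartheta_{a,b}(\tau,z)=\sum_{\lambda\in a+\Gamma}\rho\Big(\lambda+\frac{\operatorname{Im}z}{\operatorname{Im}\tau}\Big)\,q^{-\lambda^2/2}e^{-2\pi i\lambda(z+b)} .$$

**(C)** [GZ, §3], [Z, Ch. 2]. *This series converges when no argument of $\rho$ is orthogonal to $F$ or $G$. It extends meromorphically to $z\in\Gamma_{\mathbb C}$, and*
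$$\vartheta_{a,b}(-1/\tau,z/\tau)=i(-i\tau)^{(10-k)/2}\,e^{-\pi iz^2/\tau-2\pi i\,ab}\;\vartheta_{b,-a}(\tau,z).$$

Put
$$\Psi(\tau)=\Big\{8\,i^{1-w^2+wK}\,\theta_4^kf^{-3}e^{Q}\;\vartheta_{w/2,K/2}\big(\tau,-\alpha/(\pi f)\big)\Big\}_d .$$
Since $wF$ and $wG$ are odd, the theta series converges near $z=0$. So $\Psi$ is holomorphic on the upper half-plane. By (3), its constant term is
$$\sum_\xi\rho(\xi)\Delta_\xi=2\sum_{\xi G>0>\xi F}\Delta_\xi .$$
Under $\tau\mapsto\tau+2$ we have $f\mapsto if$, $Q\mapsto-Q$ and $q^{-\xi^2/8}\mapsto i^{-w^2}q^{-\xi^2/8}$. Thus $\Psi$ is multiplied by $i^{-w^2-3-d}=1$.

The classical transformation laws give $f(-1/\tau)=-i\tau g$, $\theta_4(-1/\tau)=\sqrt{-i\tau}\,\theta_2$, and $Q(-1/\tau)=\tilde Q+\alpha^2/(\pi i\tau g^2)$. The last summand cancels the Gaussian factor in (C). Therefore
$$\tilde\Psi(\tau):=\tau^{-2}\Psi(-1/\tau)=\Big\{8\,i^{-w^2}\theta_2^kg^{-3}e^{\tilde Q}\;\vartheta_{K/2,-w/2}\big(\tau,\alpha/(\pi ig)\big)\Big\}_d .$$

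Expand $\vartheta_{K/2,-w/2}(\tau,z)$ for small $z$ with $F\operatorname{Im}z>0$ and $G\operatorname{Im}z>0$. Its terms are indexed by characteristic vectors $s=2\lambda$. Those with $sF\ne0\ne sG$ equal $\rho(s)\,i^{sw}q^{-s^2/8}e^{-\pi isz}$.

The remaining terms have $s^2\le k-8$, by admissibility. For each value of $s^2$ they form finitely many progressions $s-2jF$ or $s-2jG$, $j\ge0$. These are geometric series with ratio $-e^{2\pi iFz}$ or $-e^{2\pi iGz}$, so their sums are holomorphic at $z=0$. After multiplication by $\theta_2^k$ they contribute $O(q)$.

Now $g$, $\tilde Q$ and $q^{-s^2/8}\theta_2^k$ involve only integral powers of $q$. So $\tilde\Psi$ is a Laurent series in $q$, with constant term
$$-4\sum_{s\in\mathcal C}\rho(s)W_{-s}=4\sum_{s\in\mathcal C}\rho(s)W_s .$$

It follows that $\Psi\,d\tau$ is invariant under $\tau\mapsto\tau+2$ and $\tau\mapsto\tau/(\tau+1)$, which generate $\Gamma^0(2)/\pm1$. It is a meromorphic differential on the compact modular curve, with poles only at the cusps $\infty$ (width 2) and $0$ (width 1). The residue theorem gives $2[\Psi]_0+[\tilde\Psi]_0=0$, which is the stated identity.

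Finally, (3) gives
$$\sum_{\xi H>0>\xi F}\Delta_\xi-\sum_{\xi H>0>\xi G}\Delta_\xi=\sum_{\xi G>0>\xi F}\Delta_\xi,$$
and the last assertion follows. ∎

## 4. A linear formula with lattice-theoretic coefficients

**Proposition 3.** *Let $\Lambda\in\Gamma$ with $\Lambda-w$ characteristic and $N:=(\Lambda^2-k+5-d)/4>0$. There are polynomials $A_\Lambda(s)$ in $(\alpha,x)$, for $s\in\mathcal C$, which depend only on $(\Gamma,w,d,\Lambda,s)$ and have the following property. For every surface with $p_g=q=0$ and lattice $\Gamma$, and every odd ample $H$ with $\Lambda H>|KH|$,*
$$D_H=\sum_{s\in\mathcal C,\ sH<\Lambda H}\nu(s)\,A_\Lambda(s).$$

It is essential that $A_\Lambda(s)$ does not depend on the position of $K$ in $\Gamma$. The proof follows [M] and [GNY2], but allows linear systems of positive virtual dimension.

*Proof.* **Step 1: stable pairs.** Twisting by a line bundle does not change $\int_{[M_H]^{\rm vir}}\exp\mu$. So we may compute this integral with a determinant $c$ whose image in $\Gamma$ is $\Lambda+K$. Then $cH>\max(0,2KH)$, so every $E\in M_H$ has $H^2(E)=0$. Also $\chi(E)=N$.

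Let $P_\delta$ be Mochizuki's space of $\delta$-stable pairs $(E,[\varphi])$, where $\varphi$ is a nonzero section taken up to scale. For small $\delta>0$ it parametrizes $E\in M_H$ together with a point of $\mathbb PH^0(E)$. For large $\delta$ it is empty. Normalize the universal sheaf so that it has a universal section, and put
$$\omega=\tfrac12c_1(\mathbb E)/p,\qquad J(\delta)=\int_{[P_\delta]^{\rm vir}}\omega^{N-1}\exp\mu(\alpha+xp).$$
Let $P(a,n)$ be the space of rank one pairs $(I_Z(a),[\varphi])$ with $Z\in S^{[n]}$. Let $\pi$ denote projection along $S$, and let $\operatorname{Eu}$ denote the equivariant Euler class.

**(D) Transition formula** [M, §1.3 and Ch. 7]. *The jump of $J$ at a critical value of $\delta$ is a sum of terms*
$$\int_{[P(a_1,n_1)]^{\rm vir}\times S^{[n_2]}}\operatorname*{Res}_{t_2=0}\frac{\big(\frac{t_1+t_2}2\big)^{N-1}\exp\mu_{E_1\oplus E_2}(\alpha+xp)}{\operatorname{Eu}\big(R\pi_*E_2-R\mathcal Hom_\pi(E_1,E_2)-R\mathcal Hom_\pi(E_2,E_1)\big)} .$$
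*Here $E_j=\mathcal I_j(a_j)e^{t_j}$, the $\mathcal I_j$ are the universal ideals, and $t_1$ is the hyperplane class on $P(a_1,n_1)$. As $\delta$ runs through all critical values, each choice with $a_1+a_2=c$, $a_1$ effective, $(a_2-a_1)H>0$ and $n_1+n_2=c_2-a_1a_2$ occurs once.*

(Mochizuki uses oriented sheaves and the variable $(t_1+t_2)/2$. This halves both sides.)

To evaluate integrals over spaces of sections, let $\mathcal G$ be a family of sheaves with $H^2=0$ over $B=M_H$ or $B=S^{[n_1]}$. Write $R\pi_*\mathcal G=[V_0\to V_1]$. The space $P$ of nonzero sections up to scale is the zero scheme of a section of $V_1(1)$ on $\mathbb P(V_0)$. Its virtual tangent class is $T_B^{\rm vir}+V_0(1)-\mathcal O-V_1(1)$.

The virtual class of a projective scheme depends only on its virtual tangent class [Si]. So $[P]^{\rm vir}$ is the localized Euler class of $V_1(1)$ applied to the pull-back of $[B]^{\rm vir}$. For the hyperplane class $t$, the projective bundle formula then gives
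$$\int_{[P]^{\rm vir}}\phi(t)=\int_{[B]^{\rm vir}}\operatorname*{Res}_{t=0}\frac{\phi(t)}{\operatorname{Eu}(R\pi_*\mathcal G\,e^t)} . \tag{5}$$

For $B=M_H$, the complex has rank $N$ and $\omega-t$ is pulled back from $B$. So $J(\delta)=\int_{[M_H]^{\rm vir}}\exp\mu$ for small $\delta$. Formula (5) also applies to $P(a_1,n_1)$, because $h^2(a_1)=0$ when $a_1$ is effective and $p_g=0$.

Put $\xi=a_2-a_1$, $s_j=2a_j-K$ and $n=n_1+n_2=(d+3+\xi^2)/4$. Let $\mathcal Z_j$ be the universal subschemes and $a_j^{[n_j]}$ the tautological bundles. Let
$$N_{ij}=R\Gamma(a_j-a_i)-R\mathcal Hom_\pi(\mathcal I_i(a_i),\mathcal I_j(a_j)),$$
$$Z_n=\sum_{n_1+n_2=n}\int_{S^{[n_1]}\times S^{[n_2]}}e^{([\mathcal Z_1]+[\mathcal Z_2])/(\alpha+xp)}\,\frac{\operatorname{Eu}(a_1^{[n_1]}e^{t_1})\operatorname{Eu}(a_2^{[n_2]}e^{t_2})}{\operatorname{Eu}(N_{12}e^{t_2-t_1})\operatorname{Eu}(N_{21}e^{t_1-t_2})},$$
with $Z_n=0$ for $n<0$.

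For $E_1\oplus E_2$ we have $c_2-\frac14c_1^2=[\mathcal Z_1]+[\mathcal Z_2]-\frac14(\xi+t_2-t_1)^2$. Also $\chi(\pm\xi)=1+(\xi^2\mp\xi K)/2$. Summing (D) over all critical values and applying (5), we obtain
$$\int_{[M_H]^{\rm vir}}\exp\mu(\alpha+xp)=\sum_{a_1\text{ effective},\ \xi H>0}(-1)^{(\xi^2+\xi K)/2}\,R, \tag{6}$$
where
$$R=\operatorname*{Res}_{t_2=0}\operatorname*{Res}_{t_1=0}\Big(\frac{t_1+t_2}2\Big)^{N-1}\frac{(t_2-t_1)^{\xi^2+2}}{t_1^{\chi(a_1)}\,t_2^{\chi(a_2)}}\;e^{-(t_2-t_1)\xi\alpha/2-(t_2-t_1)^2x/4}\,Z_n . \tag{7}$$
The only denominators in $Z_n$ are powers of $t_2-t_1$. So $R=0$ unless $\chi(a_1)\ge1$, that is, unless $s_1\in\mathcal C$.

**Step 2: $Z_n$ depends only on $k$, $x$ and the products among $s_1,s_2,\alpha$.** We use two known results.

**(E) Universality** [EGL], in the form used in [GNY1, §5] and [GNY2, §4]. *$Z_n$ is a universal polynomial over $\mathbb Q(t_1,t_2)$ in $x$, $c_2(S)$ and the products among $a_1,a_2,\alpha,K$.*

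For the second result, let a torus act on $\mathbb C^2$ with tangent weights $\varepsilon_1,\varepsilon_2$. Nekrasov's function with one fundamental matter field is the following sum over pairs of monomial ideals $I_1,I_2$ of finite colengths $n_1,n_2$:
$$\mathsf Z(\varepsilon;y_1,y_2,u)=\sum_{I_1,I_2}u^{n_1+n_2}\frac{\prod_j\operatorname{Eu}\big((\mathcal O/I_j)\,e^{y_j-(\varepsilon_1+\varepsilon_2)/2}\big)}{\prod_{i,j}\operatorname{Eu}\big((\chi(\mathcal O,\mathcal O)-\chi(I_i,I_j))\,e^{y_j-y_i}\big)} .$$

**(F)** [GNY2, §§3, 5]. *The series $\varepsilon_1\varepsilon_2\log\mathsf Z$ is regular at $\varepsilon=0$ and has no linear term:*
$$\varepsilon_1\varepsilon_2\log\mathsf Z=\mathsf F_0+(\varepsilon_1+\varepsilon_2)^2\,\mathsf F_1+\varepsilon_1\varepsilon_2\,\mathsf F_2+O(\varepsilon^3).$$
The absence of a linear term relies on the shift by $(\varepsilon_1+\varepsilon_2)/2$ in the numerator. It also follows from the symmetry $\varepsilon\mapsto-\varepsilon$ obtained from [O].

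Suppose first that $S$ is toric. Choose equivariant lifts of $a_1$, $a_2$ and of the Poincaré dual $\gamma$ of $\alpha+xp$. Localization on the Hilbert schemes writes the equivariant version of $\sum Z_nu^n$ as a product over the fixed points $v\in S$:
$$\prod_v\mathsf Z\big(\varepsilon(v);\ t_1+\tfrac12s_1|_v,\ t_2+\tfrac12s_2|_v,\ ue^{\gamma|_v}\big).$$
Take logarithms, apply (F) and localization on $S$, and pass to the nonequivariant limit. This gives
$$\log\sum_nZ_nu^n=\int_S\mathsf F_0\big(t_1+\tfrac{s_1}2,\,t_2+\tfrac{s_2}2,\,ue^\gamma\big)+k\,\mathsf F_1(t_1,t_2,u)+(12-k)\,\mathsf F_2(t_1,t_2,u). \tag{8}$$

By (E) and $c_2(S)=12-k$, each coefficient of (8) is a polynomial identity in $k$, $x$ and the nine other products among $s_1,s_2,\alpha,K$. Toric surfaces realize every $k<0$. For each such surface, $K^\perp$ is nondegenerate of rank at least 3, so the nine products take a Zariski dense set of values. Hence (8) holds for every surface with $p_g=q=0$. Its right side involves none of $Ks_1$, $Ks_2$, $K\alpha$.

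**Step 3: conclusion.** Put $s=s_1$. Then $\xi=\Lambda-s$, $s_2=2\Lambda-s$ and $\chi(a_j)=1+(s_j^2-k)/8$. So $R$ depends only on $(\Gamma,d,\Lambda,s)$. Since $K$ is characteristic,
$$(-1)^{(w^2+wK)/2}(-1)^{(\xi^2+\xi K)/2}=(-1)^{(\xi-w)^2/4}.$$
Thus $A_\Lambda(s)=(-1)^{(\Lambda-s-w)^2/4}R$ has the required properties. ∎

## 5. Rational surfaces

**Lemma 4.** *The Theorem holds for a blow-up $Y$ of $\mathbb P^2$ at distinct points.*

*Proof.* The existence of an admissible class implies that $w$ is neither characteristic nor in $2\Gamma$. By Lemma 2 we may therefore take $F=h-e_i$. This is the fibre class of a map $Y\to\mathbb P^1$ with general fibre $\mathbb P^1$.

If $a$ is effective, then $(2a-K)F\ge2$. So $SW_F=0$ by Lemma 1(a).

Take $H$ odd, and let $H'=H+2jF$ with $j\gg0$. A rank two sheaf of odd fibre degree is unstable on the generic fibre. So it has a saturated rank one subsheaf of class $a$ such that $\xi=2a-w$ satisfies $\xi F>0$ and $\xi^2\ge-d-3$. Stability for $H'$ would require $\xi H<-2j\,\xi F<0$. By the finiteness fact, this is impossible for large $j$. Hence $M_{H'}=\emptyset$.

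For large $j$, the classes with $\xi^2\ge-d-3$ and $\xi H>0>\xi H'$ are exactly those with $\xi^2\ge-d-3$ and $\xi H>0>\xi F$. Now (A) gives (2). ∎

For a marking $h,e_1,\dots,e_n$ with $n\ge10$, define its *region* to be the open set of classes $\ell h-\sum m_ie_i$ satisfying
$$m_i>0,\qquad \ell>m_i+m_j+m_l\quad(i,j,l\text{ distinct}),\qquad 3\ell>\sum_i m_i. \tag{9}$$
The next lemma is classical. Part (a) goes back to Harbourne, and part (b) to Vinberg's description of the reflection group of this lattice.

**Lemma 5.**

(a) *On the blow-up $Y$ of $\mathbb P^2$ at $n$ distinct points of a smooth cubic, every class $L$ in the region is ample and has $K_YL<0$.*

(b) *Let $n=10$. Every integral $L\in\mathcal P$ that is orthogonal to no vector of square $-1$ or $-2$ lies in the region of some marking.*

*Proof.* (a) Let $C=-K_Y$ be the strict transform of the cubic. Order the points so that $m_1\ge\dots\ge m_n$, and put $m_{n+1}=0$. Then
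$$L=(\ell-m_1-m_2-m_3)h+\sum_{i=1,2}(m_i-m_3)(h-e_i)+\sum_{j\ge3}(m_j-m_{j+1})(C+e_{j+1}+\dots+e_n).$$
This is a nef class plus an effective divisor supported on $C$ and the $e_i$. By (9), $LC>0$ and $Le_i>0$. So $L$ is nef. The region is open, so it consists of ample classes.

(b) Choose a marking that minimizes the positive integer $\ell=Lh$, and change the signs of the $e_i$ so that $m_i\ge0$. Let $v=h-e_i-e_j-e_l$, of square $-2$, or $v=3h-\sum e_i$, of square $-1$. Reflection in $v$ is integral and preserves $\mathcal P$. It sends $h$ to $h+v$ or $h+6v$ respectively. Minimality gives $Lv\ge0$. The hypothesis on $L$ makes all these inequalities strict. ∎

We need one rational surface with nonzero Seiberg–Witten function.

**(G)** [A]. *On the blow-up $Y_1$ of $\mathbb P^2$ at ten general points, $L_1=13h-4\sum e_i$ is ample.*

This class embeds $Y_1$ as Alexander's surface of degree 9 in $\mathbb P^4$. For very general points, ampleness also follows from Biran's theorem [B] that $19h-6\sum e_i$ is nef.

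We have $L_1^2=9$ and $K_{Y_1}L_1=1$. So $sL_1$ is odd for every characteristic $s$. An effective $a$ with $(2a-K_{Y_1})L_1<0$ must be zero. With $\sigma=3h-\sum e_i=-K_{Y_1}$, Lemma 1(a) gives
$$SW^{Y_1}_{L_1}(\pm\sigma)=\pm1,\qquad SW^{Y_1}_{L_1}(s)=0\quad\text{for }s\ne\pm\sigma. \tag{10}$$

Reflection in $\sigma$ sends $L_1$ to $L_1-2\sigma=7h-2\sum e_i$, which satisfies (9). So *$L_1$ lies in the region of the reflected marking.*

## 6. Proof of the Theorem

### 6.1 The error term

Fix $\Gamma,\mathcal P,w,d,F$. Choose $\Lambda_0$ with $\Lambda_0-w$ characteristic, and choose $L_0\in\Gamma\cap\mathcal P$. Put $\Lambda=\Lambda_0+2mL_0$. For odd $L\in\mathcal P$ define
$$U_m(L)=\sum_{s\in\mathcal C,\ sL<\Lambda L}\eta(sL)A_\Lambda(s),\qquad 
V(L)=\sum_{\xi L>0>\xi F}\Delta_\xi+\sum_{s\in\mathcal C}\big(\eta(sL)-\eta(sF)\big)W_s, \tag{11}$$
and put $B_m(s)=A_\Lambda(s)-W_s$. The sums are finite, and all these quantities depend only on lattice data.

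Let $X$ be any surface with $p_g=q=0$, together with an identification of its lattice with $\Gamma$ that preserves positive cones. Let $L$ be odd and ample on $X$. The right side of (2) for $(X,L)$ equals $|T_X|V(L)+\sum_s SW^X_L(s)W_s$.

For $m\gg0$, Proposition 3 applies to $(X,L)$, and $sL<\Lambda L$ on the finite support of $SW^X_L$. So the left side of (2) minus the right side is
$$\operatorname{Err}(X,L)=|T_X|\big(U_m(L)-V(L)\big)+\sum_{s\in\mathcal C}SW_L^X(s)\,B_m(s)\qquad(m\gg0). \tag{12}$$
We will use (12) for only finitely many pairs $(X,L)$, all chosen independently of $m$. One large $m$ therefore serves for all of them.

### 6.2 The case $k\le-1$

A minimal model $S_0$ of $S$ is either rational or has nef canonical class. In both cases $K_{S_0}^2\ge0$. So $S\to S_0$ factors through a surface $S_1$ with $K_{S_1}^2=-1$. Write
$$\Gamma=\Gamma_1\oplus\mathbb Ze_1'\oplus\dots\oplus\mathbb Ze_r',$$
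where the $e_j'$ are the total transforms of the exceptional curves of $S\to S_1$. The lattice $\Gamma_1$ of $S_1$ is odd and unimodular of signature $(1,10)$, so it has markings. Below, "close" refers to rays.

**Step 1: the first term of (12) vanishes on regions.** Let $L$ be odd and in the region of a marking of $\Gamma$. Use this marking to identify $\Gamma$ with the lattice of the surface $Y$ in Lemma 5(a). Then $SW^Y_L=0$ by Lemma 1(b), and $\operatorname{Err}(Y,L)=0$ by Lemma 4. Hence
$$U_m(L)=V(L)\qquad(m\gg0). \tag{13}$$
In particular, (13) holds for odd $L$ with all $Le_j'>0$ that are close enough to a class in the region of a marking of $\Gamma_1$. To see this, append the $e_j'$ to that marking.

**Step 2: a symmetry of $B_m$.** For characteristic $\sigma\in\Gamma_1$ with $\sigma^2=-1$, put
$$\bar B_m(\sigma)=\sum_{\text{all signs}}B_m(\sigma\pm e_1'\pm\dots\pm e_r').$$
We claim that
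$$\bar B_m(\sigma)=\bar B_m(-\sigma)\qquad(m\gg0). \tag{14}$$

The lattice $\sigma^\perp\subset\Gamma_1$ is even and unimodular of signature $(1,9)$, so it is unique up to isometry. The isometry that fixes $\sigma$ and is $-1$ on $\sigma^\perp$ exchanges the two positive cones. Hence $\Gamma_1$ has a marking in which $\sigma=3h-\sum_{i=1}^{10}e_i$.

Use this marking to identify $\Gamma_1$ with the lattice of the surface $Y_1$ in (G). Let $Y$ be the blow-up of $Y_1$ at $r$ further general points, and identify its exceptional classes with the $e_j'$. Choose $L$ odd, ample on $Y$, and close to $L_1$.

No $s\in\mathcal C$ is orthogonal to $L_1$. By local finiteness we may therefore assume that $\eta(sL)=\eta(sL_1)$ for all $s\in\mathcal C$. By Lemma 1(c) and (10), $SW^Y_L$ equals $1$ on the classes $\sigma+\sum\pm e_j'$, equals $-1$ on their negatives, and vanishes elsewhere.

The class $L_1$ lies in the region of the reflected marking, so (13) holds for $L$. Also $\operatorname{Err}(Y,L)=0$ by Lemma 4. Now (12) for $(Y,L)$ is exactly (14).

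**Step 3: one polarization on $S$.** Choose an ample class $H_1$ on $S_1$ that is orthogonal to no vector of $\Gamma_1$ of square $-1$ or $-2$. If $S$ is rational, also require $K_{S_1}H_1<0$; this holds close to the fibre class of a ruling.

*The function $SW^{S_1}_{H_1}$ is supported on vectors of square $-1$.* If $S$ is rational, the function is zero by Lemma 1(b). Otherwise, suppose it is nonzero at some $s$ with $s^2>-1$, so that $s^2\ge7$. By Lemma 1(a) we may assume that $-s$ lies in the positive cone. Then $s=2a-K_{S_1}$ with $a$ effective.

Push forward to $S_0$. We obtain $s_0=2a_0-K_{S_0}$ with $a_0$ effective and $-s_0$ in the positive cone. Lemma 1(c) gives $s_0^2>K_{S_0}^2$, while Lemma 1(d) gives $s_0=-K_{S_0}$. This is a contradiction.

Now take $H$ odd, ample on $S$, and close to $H_1$. By Lemma 5(b) and Step 1, (13) holds for $H$.

The $\Gamma_1$-component of any $s\in\mathcal C$ has square $-1$ or at least 7. So $sH_1\ne0$, and we may assume that $\eta(sH)=\eta(sH_1)$ on $\mathcal C$. By Lemma 1(c), $SW^S_H$ is supported on the classes $\sigma+\sum\pm e_j'$ with $\sigma^2=-1$, where it takes the value $SW^{S_1}_{H_1}(\sigma)$. Thus (12) becomes
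$$\operatorname{Err}(S,H)=\sum_\sigma SW^{S_1}_{H_1}(\sigma)\,\bar B_m(\sigma).$$
This is a finite sum. The first factor is odd in $\sigma$ by Lemma 1(a), and the second is even by (14). So $\operatorname{Err}(S,H)=0$.

**Step 4: all polarizations.** By (A) and (3), the two sides of (2) change by the same amount when $H$ changes. So (2) holds in every chamber of the ample cone.

### 6.3 The case $k\ge0$

We use induction on $k$. Let $\hat S$ be a one-point blow-up of $S$, and keep the same $w$, $F$ and $\alpha$. By Lemma 1(c), $F$ is admissible on $\hat S$, and $\widehat{SW}_F(s+re)=SW_F(s)$ on $\hat{\mathcal C}$.

Take $H$ odd and $\delta>0$ small. For every $\hat\xi=\xi+2je$ with $\hat\xi^2\ge-d-3$, the number $\hat\xi(H-\delta e)$ has the sign of $\xi H$. By (4), the right side of (2) for $(\hat S,H-\delta e)$ equals that for $(S,H)$. The left sides agree by (B). Since (2) holds for $\hat S$, it holds for $S$. ∎

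## 7. The corollaries and two checks

*Proof of Corollary 1.* If an admissible class exists, the expression equals $V(H)$ by the Theorem. In general, let $S,S'$ be two surfaces with the same $(\Gamma,w,H)$. We must show that
$$\frac{D^S_H}{|T|}-\frac{D^{S'}_H}{|T'|}=\sum_{s\in\mathcal C}\Big(\frac{\nu(s)}{|T|}-\frac{\nu'(s)}{|T'|}\Big)W_s. \tag{15}$$

Suppose $w\notin2\Gamma$. After one blow-up there is an admissible class, so (15) holds for the blow-ups. It descends to $S,S'$ by (B), Lemma 1(c) and (4).

Suppose $w\in2\Gamma$. Apply (15) on the blow-ups with class $w+e$, evaluated at $\alpha+te$. Jacobi's identity
$$\sum_{r\text{ odd}}(-1)^{(r-1)/2}\,r\,q^{r^2/8}=\theta_2\theta_3\theta_4$$
shows that the coefficient of $t$ in $\sum_{r\text{ odd}}\hat W_{s+re}$ is $W_s$. With Lemma 1(c), this gives (15). ∎

*Proof of Corollary 2.* By Lemma 1(a) and (d), $SW^S_H(\mp K)=\pm1$ and all other values vanish. By Lemma 1(b), $SW^Y_H=0$. Corollary 1 gives $D^S_H=|T|D^Y_H+W_{-K}-W_K$. Now use (1). ∎

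The following checks are not used in the proofs.

**Numerical Godeaux surfaces.** Take $k=1$, $w=K$, $d=0$ and $H$ close to $K$. Identify $K$ with $-K_Y$ on a del Pezzo surface of degree one. The moduli space on $Y$ is empty, by Riemann–Roch and Serre duality. So the virtual number of sheaves on $S$ is 8. This agrees with Kotschick's calculation for the Barlow surface [K].

**Fake projective planes.** Here $\Gamma=\mathbb Zh$ and $K=3h$. For $w=h$ and $d=0$, Corollary 2 gives the virtual number $2048-|T|$.

One can also evaluate (6) directly with $c=7h$. Each of the $|T|-1$ effective classes numerically equal to $K$ contributes $-1$. The class $a_1=0$ contributes $\frac14\int_{S^{[13]}}s_{26}\big((10h)^{[13]}\big)$, which is $8188/4=2047$ by Lehn's formula [MOP]. The total is again $2048-|T|$.
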